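\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ZS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Microlocal $L^p$ estimates and random waves]{Microlocal $L^p$ estimates for eigenfunctions and Berry's random wave conjecture}
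\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension $n\ge2$, Berry's random wave conjecture with convergence of moments is equivalent to a family of upper bounds. On a compact manifold with ergodic geodesic flow, eigenfunctions that are bounded in each $L^p$, $p<\infty$, converge locally to the Gaussian random wave if and only if their microlocal pieces obey a scale-invariant $L^{2n}$ estimate and some fixed power saving over the trivial estimate in all higher $L^p$.

This follows from an unconditional dichotomy. An ergodic solution of the Helmholtz equation that satisfies the $L^{2n}$ estimate is either Gaussian, or correlates with a fixed pattern on balls of radius $L$ with probability at least $L^{-O(1)}$. The dichotomy is false for the paraboloid.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{From $L^p$ estimates to random waves}
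Let $M$ be a closed Riemannian manifold of dimension $n\ge2$, with its volume normalized to be $1$. We consider a sequence of real eigenfunctions
\[
-\Delta e_\lambda=\lambda^2e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1,\qquad\lambda\to\infty .
\]
Their $L^p$ norms obey the universal bounds of Sogge \cite{Sog}. For subcritical $p$, growth of these norms is governed by concentration on geodesic tubes. This is the content of the Kakeya--Nikodym estimates of Blair and Sogge \cite{BS}. Their range of exponents was enlarged by Gao, Wu and Xi \cite{GWX}, who worked with microlocal norms, and completed up to a factor $\lambda^\e$ by Liu and Xi \cite{LX}. Estimates of this kind give power savings for Hecke--Maass forms \cite{GWX,HH}.

In negative curvature one wants such estimates because they quantify the equidistribution predicted by Berry \cite{Ber}. We use the formulation of \cite{ABL,Ing}. Identify $T_xM$ with $\R^n$ by an orthonormal frame, and put
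\[
e_{\lambda,x}(y)=e_\lambda(\exp_x(y/\lambda)),\qquad y\in\R^n .
\]
Let $\Psi$ be the centered stationary Gaussian field on $\R^n$ whose spectral measure is the uniform probability measure on the unit sphere $\ZS$. The sequence \emph{satisfies Berry's conjecture} if $e_{\lambda,x}\to\Psi$ in law in $C^\infty(\R^n)$, whenever $x$ is uniformly distributed in a fixed open set and the frame is chosen uniformly. This implies quantum unique ergodicity and a Gaussian value distribution. The usual strong form of the conjecture asks for convergence of moments too, that is, for $\|e_\lambda\|_{L^p}$ to stay bounded for every $p<\infty$.

Berry's conjecture prescribes an exact limit law, so it appears to lie beyond any upper bound. Our main result is that it does not. For $L\ge1$ let
\[
\cG_L=\{g\in L^2(\R^n):\ \supp g\subset \overline{B_L},\ \|g\|_{2}\le L^{-1/2}\}.
\]
The trace inequality of Agmon and H\"ormander \cite{AH} says that
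\begin{equation}\label{eq:AH}
\|\widehat g\|_{L^2(\ZS)}\lesssim1,\qquad g\in\cG_L .
\end{equation}
Thus convolution with $g$ is an $L^2$-normalized microlocalization in direction, at angular resolution $1/L$. Define the \emph{microlocal $L^p$ norm} of the sequence by
\[
\cN_p(L)=\limsup_{R\to\infty}\,\limsup_{\lambda\to\infty}
\Big(\int_M\ \sup_{g\in\cG_L}\fint_{B_R}|e_{\lambda,x}*g|^p\,dy\,dx\Big)^{1/p}.
\]
The supremum lets the microlocalization vary slowly with the base point. If $p\ge2$ and $\|e_\lambda\|_{L^p}$ is bounded, the Cauchy--Schwarz inequality gives the trivial estimate $\cN_p(L)\lesssim_p L^{(n-1)/2}$.

\begin{theorem}[Berry's conjecture is equivalent to upper bounds]\label{thm:main}
Let $n\ge2$, and suppose that the geodesic flow of $M$ is ergodic. Suppose that $\sup_\lambda\|e_\lambda\|_{L^p}<\infty$ for every $p<\infty$. Then the following are equivalent.
\begin{itemize}
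\item[\rm(i)] The sequence satisfies Berry's conjecture.
\item[\rm(ii)] $\cN_p(L)\lesssim\sqrt p$ for all $p\ge2$ and $L\ge1$.
\item[\rm(iii)] $\sup_L\cN_{2n}(L)<\infty$, and there is $\kappa>0$ such that
\[
\cN_p(L)\lesssim_p L^{\frac{n-1}2-\kappa}\qquad\text{for all }p\ge2\text{ and }L\ge1 .
\]
\end{itemize}
Without the ergodicity assumption, {\rm(iii)} implies that in any smooth local frame, every limit law of $(x,e_{\lambda,x})$ is Gaussian conditionally on $x$. Its spectral measure is the fiber over $x$ of the corresponding semiclassical measure.
\end{theorem}

In particular, an arbitrarily small power saving in (iii) improves itself to the optimal estimate (ii), and every moment $\int_Me_\lambda^k$ then converges to its Gaussian value. No asymptotic information about any moment is assumed, apart from the normalization.

\subsection{Stationary solutions of the Helmholtz equation}
A \emph{system} is a standard probability space with a measure-preserving action $\tau$ of $\R^n$. A \emph{wave} is an $L^2$ function $u$ on a system whose spectral measure is carried by $\ZS$. We identify it with the random field $u(x)=u\circ\tau_x$, which almost surely solves $\Delta u+u=0$. The wave is \emph{ergodic} if the law of this field is. Multipliers $f(D)$ are defined by the spectral theorem. Consider the condition
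\begin{equation}\tag{$\mathrm H_p$}
\|f(D)u\|_{p}\le A_p\|f\|_{L^2(\ZS)}\qquad\text{for all }f\in C^\infty(\ZS),
\end{equation}
where the norm on the left is taken on the probability space. Condition $(\mathrm H_2)$ says that the spectral measure has a bounded density.

\begin{theorem}[Gaussian waves or repeated patterns]\label{thm:dich}
Let $n\ge2$, and let $u$ be a real ergodic wave satisfying $(\mathrm H_{2n})$. Then exactly one of the following holds.
\begin{itemize}
\item[\rm(a)] $u$ is a Gaussian field.
\item[\rm(b)] There are $c,\alpha>0$ such that, for every large dyadic $L$, some $g\in\cG_L$ satisfies
\[
\PP\big(|u*g(0)|\ge cL^{\frac{n-1}2}\big)\ge L^{-\alpha}.
\]
\end{itemize}
\end{theorem}

In case (a) the probability in (b) is $O(\exp(-c'L^{n-1}))$, by \eqref{eq:AH}. So there is no behavior between the polynomial and the Gaussian one. Chebyshev's inequality gives the following consequence.

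\begin{corollary}\label{cor:hyp}
A real ergodic wave that satisfies $(\mathrm H_p)$ for every $p<\infty$ is Gaussian, however fast the constants $A_p$ grow.
\end{corollary}

The main ingredient is a statement about conditional covariances, which needs no moments beyond the second. Let $w$ be a wave and $\cT$ a factor of its system, and put
\[
\Gamma(x,y)=\E\big[w(x)\overline{w(y)}\,\big|\,\cT\big].
\]
We call $\Gamma$ \emph{weakly mixing} if
\begin{equation}\label{eq:wm}
\inf_\nu\ \E\Big(\iint|\Gamma(x,y)|^2\,d\nu(x)\,d\nu(y)\Big)^{1/2}=0,
\end{equation}
where $\nu$ ranges over compactly supported probability measures on $\R^n$.

\begin{theorem}[Conditional covariances are deterministic]\label{thm:cov}
Let $n\ge2$. Suppose that $\cT$ is ergodic, that the spectral measure of $w$ is absolutely continuous on $\ZS$, and that $\Gamma$ is weakly mixing. Then $\Gamma(x,y)$ is almost surely constant for all $x,y$.
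\end{theorem}

\subsection{Discussion and remarks}
Known Gaussian limits for eigenfunctions rest on explicit structure or on added randomness. Bourgain \cite{Bou} treated toral eigenfunctions by counting additive relations between lattice points. Ingremeau and Rivera \cite{IR} treated the evolution of generic Lagrangian states. Backhausz and Szegedy \cite{BSz} treated random regular graphs by an entropy argument. Individual moments are also known in some cases; see \cite{WZ} for cubic moments on surfaces, and \cite{Four} for the fourth moment of Hecke--Maass forms on the modular surface. We know of no earlier published result that deduces the random wave law from $L^p$ upper bounds on a general manifold.

The closest antecedent of Theorem \ref{thm:dich} is the theorem of Foia\c s and Str\u atil\u a \cite{FS}: an ergodic process with continuous spectral measure on a Kronecker set is Gaussian. A Kronecker set has no additive relations, whereas the sphere has many. For $n\ge3$ even the equation $\xi_1+\xi_2=\xi_3+\xi_4$ has large families of nontrivial solutions, so the $L^4$ orthogonality that is available on the circle is lost. Theorem \ref{thm:cov} is our substitute for it. Its proof adapts an idea of De Philippis and Rindler \cite{DR}, who combined positivity with a weak type estimate to study measures satisfying a differential constraint. We apply this idea at large scales to an operator-valued stress tensor, using Parcet's noncommutative Calder\'on--Zygmund theorem \cite{Par}.

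To prove Theorem \ref{thm:dich} we try to write $u$ as a martingale with small increments and deterministic conditional variances. Velocity averaging \cite{GLPS} and multilinear restriction \cite{BCT} supply the Lindeberg condition. If $u$ has many different local patterns, then the theorems of Ramsey and de Finetti produce the next increment, and Theorem \ref{thm:cov} shows that its variance is deterministic. So either the martingale exhausts $u$, or there are few patterns.

\begin{remark}
Theorem \ref{thm:main} is an equivalence, and does not prove Berry's conjecture. We have not verified its hypotheses on any negatively curved manifold. We also leave open whether alternative (b) of Theorem \ref{thm:dich} can occur. If it cannot, then the second condition in (iii) is redundant. The non-Gaussian limit laws of theta sums \cite{Mar} suggest that excluding (b) requires distinguishing the circle from the parabola.
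\end{remark}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} sets up cap decompositions and reduces Theorem \ref{thm:dich} to two propositions. Theorem \ref{thm:cov} is proved in Section \ref{sec:cov}, and the two propositions in Sections \ref{sec:clt} and \ref{sec:cover}. Section \ref{sec:eig} returns to eigenfunctions, and Section \ref{sec:ex} contains examples.

\subsection*{Notation}
$B_r$ is the ball of radius $r$ about the origin, and $\fint$ denotes an average. The sphere $\ZS\subset\R^n$ carries its uniform probability measure, and $D=-i\nabla$. The $\sigma$-algebra of invariant sets of a system is $\cI$. Conditioning on a wave means conditioning on the whole field. For a compact operator $T$, we write $\|T\|_1$ and $\|T\|_{\rm HS}$ for the trace and Hilbert--Schmidt norms, and $N(T,s)$ for the number of singular values exceeding $s$. We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $n$ and on the fixed data, such as $A_{2n}$. Further dependence is shown by subscripts.

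\section{Cap decompositions and preliminaries}\label{sec:prelim}

Every system has a \emph{compact model}, in which the space is compact metric and the action is continuous \cite{Var}. For $f\in C^\infty(\ZS)$, the operator $f(D)$ acts on a wave by pathwise convolution with a Schwartz function. Conditional expectation onto a factor commutes with translations. Hence it commutes with $f(D)$ and with $\E[\,\cdot\,|\cI]$, maps waves to waves, and preserves $(\mathrm H_p)$.

\subsection{Caps and velocity averaging}
Fix an even function $0\le b\in C_c^\infty((-1,1))$ with $b(0)>0$. For $0<\delta\le1$ and $\theta\in\ZS$ put $b_\theta(\xi)=c_\delta b(|\xi-\theta|/\delta)$. Here $c_\delta\sim\delta^{-(n-1)/2}$ is chosen so that
\[
\int_\ZS b_\theta(\xi)^2\,d\xi=\int_\ZS b_\theta(\xi)^2\,d\theta=1\qquad(\theta,\xi\in\ZS).
\]
For a wave $v$, let $v_\theta=b_\theta(D)v$ and $\tilde v_\theta=\delta^{-1}(D-\theta)v_\theta$. Under $(\mathrm H_4)$, both are bounded in $L^4$ uniformly in $\theta$ and $\delta$. For two waves $v,w$ put
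\[
q_\theta=v_\theta\overline{w_\theta},\qquad Q_\delta(v,w)=\int_\ZS q_\theta\,d\theta .
\]
The spectral theorem gives
\begin{equation}\label{eq:Qmean}
\E[Q_\delta(v,w)|\cI]=\E[v\overline w|\cI].
\end{equation}
Any two solutions $a_1,a_2$ of the Helmholtz equation satisfy
\begin{equation}\label{eq:wron}
\dv\big(Da_1\,\overline{a_2}+a_1\overline{Da_2}\big)=0 .
\end{equation}
Applied to $v_\theta$ and $w_\theta$, this becomes the pathwise identity
\begin{equation}\label{eq:transport}
\theta\cdot\nabla q_\theta=\delta\dv r_\theta,\qquad
r_\theta=-\tfrac12\big(\tilde v_\theta\overline{w_\theta}+v_\theta\overline{\tilde w_\theta}\big).
\end{equation}
We exploit it through the averaging argument of \cite{GLPS}.

\begin{lemma}\label{lem:avg}
Let $0<\delta\le1$. Suppose that $\theta\cdot\nabla q_\theta=\delta\dv r_\theta+s_\theta$ on $\R^n$, with $q,r,s\in L^2(\R^n\times\ZS)$. If $|\phi|\le1$, then for almost every $k\ne0$,
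\[
\Big|\int_\ZS\phi(\theta)\widehat q_\theta(k)\,d\theta\Big|^2\lesssim
\delta\int_\ZS\Big(|\widehat q_\theta(k)|^2+|\widehat r_\theta(k)|^2+\frac{|\widehat s_\theta(k)|^2}{\delta^2|k|^2}\Big)d\theta .
\]
\end{lemma}

\begin{proof}
Let $t=|\theta\cdot k|/|k|$. The set $\{t\le\delta\}$ has measure $O(\delta)$. On its complement, $|\widehat q_\theta|\le t^{-1}(\delta|\widehat r_\theta|+|\widehat s_\theta|/|k|)$, and $\int_{t>\delta}t^{-2}d\theta\lesssim\delta^{-1}$. Apply Cauchy--Schwarz on each of the two sets.
\end{proof}

The same proof applies to \eqref{eq:transport} at each nonzero frequency in the spectral decomposition of $L^2$ of the system. Therefore
\begin{equation}\label{eq:var}
\big\|Q_\delta(v,w)-\E[v\overline w|\cI]\big\|_2^2\lesssim\delta\int_\ZS\big(\|q_\theta\|_2^2+\|r_\theta\|_2^2\big)\,d\theta .
\end{equation}

\subsection{Reduction to two propositions}

\begin{definition}
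Let $v$ be a real ergodic wave. A \emph{step of size $s$} from $v$ is a stationary coupling of $v$ with a real ergodic wave $v^\flat$ such that $w=v-v^\flat$ satisfies
\[
\E[w|v^\flat]=0,\qquad \E[w^2|v^\flat]=\E[w^2|\cI]=s .
\]
We call $v$ \emph{$\e$-rigid} if it has no step of size $s\in[\e^2/400,\e^2]$.
\end{definition}

\begin{proposition}[A non-Gaussian wave has a rigid part]\label{prop:clt}
Let $u$ be a real ergodic wave satisfying $(\mathrm H_{2n})$, with $\|u\|_2=1$. Suppose that $u(0)$ is not Gaussian. Then there is $c_0>0$ such that, for every small $\e>0$, there is a stationary coupling of $u$ with an $\e$-rigid wave $v$ satisfying $\E[u|v]=v$ and $\|v\|_2^2\ge c_0$.
\end{proposition}

\begin{proposition}[A rigid wave has few patterns]\label{prop:cover}
Let $v$ be an $\e$-rigid wave satisfying $(\mathrm H_4)$, with $\|v\|_2\le1$, and let $\eta>0$. Then there is $\alpha$ such that, for every large dyadic $L$, there are at most $L^\alpha$ real functions $g_i$ with $\fint_{B_L}g_i^2\le2$ and
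\[
\PP\Big(\min_i\fint_{B_L}|v-g_i|^2\le\e^2\Big)\ge1-\eta .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
We have seen that (a) excludes (b). Suppose that $u$ is not Gaussian. Then some finite real linear combination $u'$ of translates of $u$ has $u'(0)$ non-Gaussian. Normalize $\|u'\|_2=1$. Apply Proposition \ref{prop:clt} to $u'$ with a small $\e\le c_0/8$, and then Proposition \ref{prop:cover} with $\eta=c_0/4$.

Both $u'$ and $v$ are ergodic, so $\E[u'v|\cI]\le1$. This variable has mean $\|v\|_2^2\ge c_0$, so it exceeds $c_0/2$ with probability at least $c_0/2$. By the ergodic theorem, for large dyadic $L$ the three inequalities
\[
\fint_{B_L}u'v\ge\frac{c_0}2,\qquad\fint_{B_L}u'^2\le4,\qquad\min_i\fint_{B_L}|v-g_i|^2\le\e^2
\]
hold together with probability at least $c_0/8$. Hence for some $i$ we have $\fint_{B_L}u'g_i\ge c_0/2-2\e\ge c_0/4$ with probability at least $c_0L^{-\alpha}/8$. Finally, $\fint_{B_L}u'g_i=u*g(0)$ for a function $g$ supported in $B_{2L}$ with $\|g\|_2\lesssim L^{-n/2}$. A constant multiple of $L^{(n-1)/2}g$ lies in $\cG_{2L}$, and (b) follows.
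\end{proof}

\section{Proof of Theorem \ref{thm:cov}}\label{sec:cov}

\subsection{A weak type inequality}
We use the following case of \cite[Theorem A]{Par}. Let $T$ be a convolution operator on $\R^d$ with bounded multiplier, whose kernel $K$ satisfies $|K(x)|+|x||\nabla K(x)|\lesssim|x|^{-d}$ away from the origin. Then every integrable matrix-valued function $F$ satisfies
\begin{equation}\label{eq:parcet}
s\int N(TF(x),s)\,dx\lesssim\int\|F(x)\|_1\,dx\qquad(s>0),
\end{equation}
with a constant independent of the size of the matrices.

\begin{lemma}\label{lem:weak}
Let $\rho\ge0$ and $\cE_{jk}$ be smooth functions on $\R^d$ with values in the self-adjoint trace class operators, whose derivatives have polynomial growth. Suppose that $\Delta\rho=-\sum\partial_j\partial_k\cE_{jk}$. Put
\[
\bar\rho=\fint_{B_R}\rho,\qquad \mathrm{Err}=\sum_{j,k}R^{-d}\int\|\cE_{jk}(x)\|_1\,(1+|x|/R)^{-d-1}dx .
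\]
\begin{itemize}
\item[\rm(a)] If each $\rho(x)$ has rank at most $N_0$, then $\tr\bar\rho\lesssim N_0\|\bar\rho\|_{\rm HS}+\mathrm{Err}$.
\item[\rm(b)] If $\rho$ and $\cE_{jk}$ are scalar, then $\bar\rho\lesssim\fint_{B_R}\min(\rho,\bar\rho)+\mathrm{Err}$.
\end{itemize}
The constants depend only on $d$.
\end{lemma}

\begin{proof}
We have
\[
Y:=\rho-e^{R^2\Delta}\rho=\sum_{j,k}T_{jk}\cE_{jk},\qquad T_{jk}=\int_0^{R^2}\partial_j\partial_ke^{t\Delta}\,dt .
\]
The operators $T_{jk}$ satisfy the hypotheses of \eqref{eq:parcet} uniformly in $R$, and their kernels have Gaussian decay beyond distance $R$. By positivity, $e^{R^2\Delta}\rho\ge2c\bar\rho$ on $B_R$ for some $c=c(d)>0$.

Let $\Pi_m$ be the spectral projection of $\bar\rho$ for the interval $(2^m,2^{m+1}]$. It has finite rank. For $x\in B_R$, the operator $\Pi_m(\rho(x)-Y(x))\Pi_m$ exceeds $2c2^m$ on the range of $\Pi_m$. The min-max principle gives
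\[
\tr\Pi_m\le N(\Pi_m\rho(x)\Pi_m,c2^m)+N(\Pi_mY(x)\Pi_m,c2^m).
\]
Multiply by $2^m$, average over $B_R$, and sum in $m$. To treat the last term, use \eqref{eq:parcet} for the part of $\Pi_m\cE_{jk}\Pi_m$ inside $B_{2R}$, and the kernel decay and Chebyshev's inequality for the rest. Since $\sum_m\|\Pi_mX\Pi_m\|_1\le\|X\|_1$, we obtain
\[
\tr\bar\rho\lesssim\sum_m2^m\fint_{B_R}N(\Pi_m\rho(x)\Pi_m,c2^m)\,dx+\mathrm{Err}.
\]
In case (a), each counting function is at most $N_0$, and only those $m$ with $2^m<\|\bar\rho\|_{\rm HS}$ contribute. In case (b), at most one $m$ contributes, and $2^m\mathbf 1_{\rho>c2^m}\lesssim\min(\rho,\bar\rho)$.
\end{proof}

\subsection{Extreme kernels}
Let $(\Omega,\mu)$ be a compact model of $\cT$. A \emph{kernel} is a family of complex measures $\Gamma(x,y)$ on $\Omega$ of the form
\[
\int F\,d\Gamma(x,y)=\langle\pi(F)U_xW,U_yW\rangle,\qquad F\in C(\Omega).
\]
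Here $\pi$ is a representation of $C(\Omega)$ on a Hilbert space $\mathfrak H$, and $U$ is a continuous unitary representation of $\R^n$ with $U_x\pi(F)U_x^*=\pi(F\circ\tau_x)$. We require that the vectors $\pi(F)U_xW$ span a dense subspace, and that the spectral measure $\sigma_\Gamma$ of $W$ is carried by $\ZS$.

The kernels with $\|W\|=1$ form a metrizable compact convex set $\cK$, under pointwise convergence of the integrals above. Compactness follows from the GNS construction, since the spectral condition gives equicontinuity in $x,y$. Write $\Gamma'\le\Gamma$ if $\Gamma'$ and $\Gamma-\Gamma'$ are kernels. As usual, such $\Gamma'$ are obtained by inserting an operator $0\le T\le1$ that commutes with $\pi$ and $U$. In particular, if $\Gamma$ is an extreme point of $\cK$, then only scalars commute with $\pi$ and $U$.

Write $\Gamma\ll\mu$ if $\Gamma(0,0)\ll\mu$. We then identify each $\Gamma(x,y)$ with its density, so that \eqref{eq:wm} makes sense. Let $\Omega_\mu$ be the set of points whose orbit averages over $B_R$ converge weakly to $\mu$. This set is invariant and has full $\mu$-measure. The restriction to it of any finite invariant measure is a multiple of $\mu$.

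\begin{lemma}\label{lem:extreme}
Let $\Gamma_0$ be an extreme point of $\cK$, and let $E$ be the linear span of $\supp\sigma_{\Gamma_0}$.
\begin{itemize}
\item[\rm(a)] There is a closed convex neighborhood $\cU$ of $\Gamma_0$ that contains no weakly mixing $\Gamma\ll\mu$ with $\supp\sigma_\Gamma\subset E$.
\item[\rm(b)] If $\Gamma_0(0,0)$ is carried by $\Omega_\mu$, then $\Gamma_0\ll\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Use orthonormal coordinates on $E\cong\R^d$. The matrix $\Theta_{jk}=\int\xi_j\xi_k\,d\sigma_{\Gamma_0}$ is positive definite. Let $\eta>0$ be small in terms of $\Theta$. If $\Gamma_i\to\Gamma_0$ and $\Gamma_i'\le\Gamma_i$, then every limit point of $\Gamma_i'$ is a multiple of $\Gamma_0$, by extremality. So we can choose $\cU$ such that
\begin{equation}\label{eq:nbhd}
\Big|\int(\xi_j\xi_k-\Theta_{jk})\,d\sigma_{\Gamma'}\Big|\le\eta\qquad\text{whenever }\Gamma'\le\Gamma\in\cU .
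\end{equation}
Fix $\Gamma\in\cU$ with $\supp\sigma_\Gamma\subset E$. Then $W(x)=U_xW$ is constant along $E^\perp$.

\smallskip
\emph{The stress tensor.} Diagonalize $\pi$ as $\mathfrak H=\int^\oplus\mathfrak H_\omega\,d\beta(\omega)$, taking $\beta=\mu$ if $\Gamma\ll\mu$. All derivatives of $W(x)$ are bounded in $\mathfrak H$. So for almost every $\omega$, the component $W_\omega(x)$ is smooth and its derivatives have polynomial growth. Write $a\otimes a'$ for the rank one operator with $\tr(T\,a\otimes a')=\langle Ta,a'\rangle$. In each fiber define functions of $x\in E$ by
\begin{gather*}
A_{jk}=\tfrac14\big(D_jD_kW\otimes W+D_jW\otimes D_kW+D_kW\otimes D_jW+W\otimes D_jD_kW\big),\\
\rho=W\otimes W,\qquad \cE_{jk}=A_{jk}-\Theta_{jk}\rho .
\end{gather*}
Since $\sum_jD_j^2W=W$, direct differentiation gives $\sum_j\partial_jA_{jk}=0$. Hence
\begin{equation}\label{eq:elliptic}
\sum\Theta_{jk}\partial_j\partial_k\rho=-\sum\partial_j\partial_k\cE_{jk}.
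\end{equation}

For a self-adjoint trace class field $X=(X_\omega)$ and an operator $T$ commuting with $\pi$, put $X[T]=\int\tr(T_\omega X_\omega)\,d\beta$. The norm $\|X\|=\int\|X_\omega\|_1d\beta$ is the maximum of $X[T]$ over self-adjoint contractions $T$ commuting with $\pi$. We have $\cE_{jk}(x)[T]=\cE_{jk}(0)[U_x^*TU_x]$. We claim that
\begin{equation}\label{eq:small}
\limsup_{r\to\infty}\Big\|\fint_{B_r\cap E}\cE_{jk}\Big\|\le2\eta .
\end{equation}
Indeed, the norm equals $\cE_{jk}(0)[\fint_{B_r\cap E}U_x^*T_rU_x\,dx]$ for suitable $T_r$. A weak limit point $T$ of these averaged operators commutes with $\pi$, and with $U_x$ for $x\in E$. Averaging also over $E^\perp$ does not change $\cE_{jk}(0)[T]$, so we may assume that $T$ commutes with all $U_x$. Its positive and negative parts define kernels $\Gamma_\pm\le\Gamma$, and
\[
\cE_{jk}(0)[T_\pm]=\int(\xi_j\xi_k-\Theta_{jk})\,d\sigma_{\Gamma_\pm}.
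\]
Thus \eqref{eq:nbhd} proves \eqref{eq:small}.

Approximating the average in \eqref{eq:small} by a Riemann sum, we find a probability measure $\nu_0$ on $E$, supported on finitely many points, say $N_0$, such that
\[
\|\nu_0*\cE_{jk}(x)\|\le3\eta\qquad\text{for all }x,j,k.
\]
The function $\rho'=\nu_0*\rho$ has rank at most $N_0$ in each fiber, and satisfies \eqref{eq:elliptic} with $\nu_0*\cE_{jk}$ on the right. After a linear change of variables depending only on $\Theta$, Lemma \ref{lem:weak} applies in almost every fiber. Let $\bar\rho_R$ be the resulting average of $\rho'$ over an ellipsoid $\mathcal B_R\subset E$. We have $\int\tr\bar\rho_R\,d\beta=1$ and $\int\mathrm{Err}\,d\beta\lesssim_\Theta\eta$. So, after integration, the error term can be absorbed.

\smallskip
\emph{Proof of {\rm(a)}.} Lemma \ref{lem:weak}(a) gives
\begin{equation}\label{eq:lower}
\int\|\bar\rho_R\|_{\rm HS}\,d\mu\gtrsim1/N_0\qquad\text{for all }R.
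\end{equation}
For a given $\nu$, the quantity in \eqref{eq:wm} is $h(\nu)=\int\|\int\rho\,d\nu\|_{\rm HS}\,d\mu$. It is unchanged if $\nu$ is translated or projected to $E$. As $R\to\infty$, the field $\bar\rho_R$ is within $o(1)$, in the norm $\|\cdot\|$, of an average over $y$ of the fields $\int\rho(x+y)\,d\nu(x)$. Hence \eqref{eq:lower} gives $h(\nu)\gtrsim1/N_0$ for every $\nu$, and $\Gamma$ is not weakly mixing.

\smallskip
\emph{Proof of {\rm(b)}.} Take $\Gamma=\Gamma_0$, and apply Lemma \ref{lem:weak}(b) to $\tr\rho'$. The probability measures $m_x=\tr\rho'(x)\,d\beta$ are translates of each other, and are carried by $\Omega_\mu$. The lemma gives $x_R\in\mathcal B_R$ such that the minimum of $m_{x_R}$ and $\fint_{\mathcal B_R}m_x\,dx$ has mass $\gtrsim1$. Translate by $-x_R$ and pass to a weak limit as $R\to\infty$. We obtain a probability measure that is not singular to $m_0$. It is invariant under $E$ by construction, and under $E^\perp$ because each $m_x$ is. Its restriction to $\Omega_\mu$ is a multiple of $\mu$, so $m_0$ is not singular to $\mu$.

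Thus the subspace of $\mathfrak H$ on which $\pi$ is absolutely continuous with respect to $\mu$ is nonzero. It is invariant under $\pi$ and $U$, so by extremality it is all of $\mathfrak H$.
\end{proof}

\subsection{Conclusion of the proof}
We may assume that $\|w\|_2=1$. Then the conditional covariance $\Gamma$ belongs to $\cK$, with $W=w$, and $\Gamma\ll\mu$. By Choquet's theorem,
\[
\Gamma=\int\Gamma_a\,dm(a)
\]
with each $\Gamma_a$ extreme. Almost every $\Gamma_a(0,0)$ is carried by $\Omega_\mu$. So $\Gamma_a\ll\mu$ by Lemma \ref{lem:extreme}(b), and we choose jointly measurable densities.

Let $E_a$ be the span of $\supp\sigma_{\Gamma_a}$. Let $H_a$ be the largest linear subspace such that $\Gamma_a(x+h,y+h)=\Gamma_a(x,y)$ for all $h\in H_a$ and all $x,y$. Put $V_a=H_a^\perp$, so that $V_a\subset E_a$. If $V_a=\{0\}$, then the densities $\Gamma_a(x,y)$ are invariant, hence constant. It therefore suffices to show that $V_a=\{0\}$ almost surely.

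\smallskip
\emph{The subspaces $V_a$ take countably many values.} Let $\mathfrak m$ be a finite measure on $\R^n$ of maximal spectral type for $L^2(\Omega,\mu)$. Call a subspace minimal if it carries a nonzero measure $\le\mathfrak m$ that vanishes on all its proper subspaces. Such measures for different subspaces are mutually singular, so there are countably many minimal subspaces. By exhaustion in order of increasing dimension, the span of the support of any measure $\ll\mathfrak m$ is a sum of minimal subspaces. This leaves countably many possibilities. Now $V_a$ is the span of the spectra of the bounded functions of the densities $\Gamma_a(x,y)$, and the claim follows.

\smallskip
\emph{The spectrum of $\Gamma_a$ lies in a translate of $V_a$.} For $h\in H_a$, the map $\pi(F)U_xW\mapsto\pi(F)U_{x+h}W$ extends to a unitary operator on the Hilbert space of $\Gamma_a$. It commutes with $\pi$ and $U$, so it is a scalar $e^{i\zeta_a\cdot h}$, with $\zeta_a\in H_a$. Consequently
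\begin{equation}\label{eq:zeta}
\Gamma_a(x+h,y)=e^{i\zeta_a\cdot h}\,\Gamma_a(x,y)\quad(h\in H_a),\qquad
\supp\sigma_{\Gamma_a}\subset\zeta_a+V_a .
\end{equation}
In particular $E_a=V_a+\R\zeta_a$.

\smallskip
Suppose now that $V_a=V\ne\{0\}$ on a set of positive measure, and let $m_V$ be the restriction of $m$ to this set.

\smallskip
\emph{Case 1: $V=\R^n$.} Choose $\Gamma_0$ in this set and in the support of $m_V$, and take $\cU$ from Lemma \ref{lem:extreme}(a). The barycenter $\Gamma'$ of $m_V|_\cU$ lies in $\cU$, and $\Gamma'\le C\Gamma$ for some $C$. The Hilbert--Schmidt norm is monotone on positive operators on $L^2(\nu)$, so $\Gamma'$ is weakly mixing. This contradicts the lemma.

\smallskip
\emph{Case 2: $V\ne\R^n$.} By \eqref{eq:zeta}, the law of $\zeta_a$ under $m_V$ is dominated by the projection of $\sigma_\Gamma$ to $V^\perp$. This projection is absolutely continuous with respect to Lebesgue measure on $V^\perp$. Disintegrate $m_V$ according to the direction of $\zeta_a$. For a typical direction $e$, we obtain a probability measure $m'$ on extreme kernels $\Gamma_a\ll\mu$ such that $\zeta_a=t_ae$, the law of $t_a$ has no atoms, and $E_a=V+\R e$ does not depend on $a$.

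Choose one of these kernels $\Gamma_0$ in the support of $m'$, take $\cU$ from Lemma \ref{lem:extreme}(a), and let $m''$ be the normalized restriction of $m'$ to $\cU$. Its barycenter $\Gamma'$ lies in $\cU$, has spectrum in $V+\R e$, and satisfies $\Gamma'\ll\mu$. By \eqref{eq:zeta},
\[
\Gamma'(se,s'e)(\omega)=\int e^{it_a(s-s')}\,\Gamma_a(0,0)(\omega)\,dm''(a).
\]
For almost every $\omega$, this is the Fourier transform of an atomless measure of mass $\Gamma'(0,0)(\omega)$. Let $\nu$ be uniform on longer and longer segments of $\R e$. Wiener's lemma and dominated convergence show that $\Gamma'$ is weakly mixing. This again contradicts the lemma, and Theorem \ref{thm:cov} is proved. \qed

\section{Proof of Proposition \ref{prop:clt}}\label{sec:clt}

\subsection{The martingale}
Start from $v_0=u$. As long as $v_{j-1}$ is not $\e$-rigid, take a step from it of size $s_j\in[\e^2/400,\e^2]$, and let $v_j=v_{j-1}^\flat$. Since $\|v_j\|_2^2=\|v_{j-1}\|_2^2-s_j$, the process stops at an $\e$-rigid wave $v_m$.

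Join the successive couplings so that the fields $v_0,\dots,v_m$ form a Markov chain. The joint law is stationary, and $v_j=\E[u|v_j,\dots,v_m]$. The waves $w_j=v_{j-1}-v_j$ are thus reverse martingale differences. Interpolation between $p=2$ and $p=\infty$ gives
\begin{equation}\label{eq:mart}
\sum_j\|f(D)w_j\|_p^p\le2^p\|f(D)u\|_p^p\lesssim\|f\|_{L^2(\ZS)}^p,\qquad2\le p\le2n .
\end{equation}

\begin{lemma}[Lindeberg condition]\label{lem:lind}
We have $\sum_j\E|w_j|^3\to0$ as $\e\to0$.
\end{lemma}

Assume the lemma. By Taylor's formula and the definition of a step,
\[
\E e^{itv_{j-1}}=\big(1-\tfrac12t^2s_j\big)\E e^{itv_j}+O\big(|t|^3\E|w_j|^3\big).
\]
Suppose that $\|v_m\|_2\to0$ along some sequence $\e\to0$. Then $\sum s_j\to1$ and $\max s_j\to0$, so iteration gives $\E e^{itu}=e^{-t^2/2}$. This is excluded by hypothesis. Hence $\|v_m\|_2^2\ge c_0>0$ for all small $\e$, and $v=v_m$ has the required properties.

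\subsection{Proof of Lemma \ref{lem:lind}}
By \eqref{eq:mart} with $f=1$ and H\"older's inequality,
\[
\sum_j\E|w_j|^3\lesssim\gamma+\Big(\sum_j\PP(|w_j|>\gamma)\Big)^{1/4}.
\]
So it suffices to show that $\sum_j\PP(|w_j|>\gamma)\to0$ for each fixed $\gamma>0$.

\smallskip
\emph{The local energy.} Let $\delta=\e^2$ and $Q_j=Q_\delta(w_j,w_j)\ge0$. We have $\E[Q_j|\cI]=s_j$ by \eqref{eq:Qmean}. By \eqref{eq:var} and \eqref{eq:mart} with $p=4$,
\[
\sum_j\E Q_j^2\lesssim\sum_js_j^2+\delta\lesssim\delta .
\]
Since $\sum_j\E Q_j\le1$, H\"older's inequality gives
\begin{equation}\label{eq:energy}
\sum_j\E Q_j^{\frac n{n-1}}\lesssim\delta^{\frac1{n-1}}.
\end{equation}

\smallskip
\emph{The narrow case.} We use the broad--narrow decomposition of \cite{BG}. Fix a large $K$. Take a smooth partition of unity $\{\chi_\varsigma\}$ on $\ZS$ subordinate to $J=J(K)$ caps $\varsigma$ of radius $K^{-n}$. For $w=w_j$, call $\varsigma$ significant if $|\chi_\varsigma(D)w|\ge\gamma/(2J)$.

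Choosing caps greedily, we find one of two things. Either the centers of all significant caps lie within $1/K$ of a hyperplane through the origin, or there are $n$ significant caps whose centers have determinant at least $K^{1-n}$ in absolute value. In the second case the $n$ caps are transversal.

In the first case, if $|w|>\gamma$, then $|\chi_\Sigma(D)w|>\gamma/2$. Here $\chi_\Sigma$ is the sum of the $\chi_\varsigma$ with centers in a slab $\Sigma$ of width $O(1/K)$, taken from a fixed family of $O(K^{n-1})$ slabs. We have $\|\chi_\Sigma\|_{L^2(\ZS)}^2\lesssim1/K$. By \eqref{eq:mart} with $p=2n$, this case contributes
\[
\lesssim\gamma^{-2n}K^{n-1}K^{-n}=\gamma^{-2n}K^{-1}
\]
to $\sum_j\PP(|w_j|>\gamma)$.

\smallskip
\emph{The broad case.} Fix transversal caps $\varsigma_1,\dots,\varsigma_n$, and let $R=1/\delta$. The multilinear restriction theorem \cite{BCT} states that, if $\widehat{F_i}$ is supported in the $1/R$-neighborhood of $\varsigma_i$, then for every $\eta>0$,
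\[
\fint_{B_R}\prod_{i=1}^n|F_i|^{\frac2{n-1}}\lesssim_{K,\eta}R^\eta\prod_{i=1}^n\big(R^{-n}\|F_i\|_{L^2(\R^n)}^2\big)^{\frac1{n-1}}.
\]
Apply this pathwise to $F_i=\psi(\cdot/R)\chi_{\varsigma_i}(D)w_j$, where $\psi$ is a Schwartz function with $|\psi|\ge1$ on $B_1$ and $\supp\widehat\psi\subset B_1$. We have
\[
F_i=\int_\ZS\psi(\cdot/R)\,(\chi_{\varsigma_i}b_\theta)(D)(w_j)_\theta\,d\theta .
\]
The integrand has Fourier support within $2\delta$ of $\theta$. For $\delta\le K^{-n}$, the operator $\delta^{(n-1)/2}(\chi_{\varsigma_i}b_\theta)(D)$ acts on waves by convolution with a kernel that is $O_N(R^{-n}(1+|x|/R)^{-N})$ for every $N$. Plancherel's theorem and Cauchy--Schwarz therefore give
\[
\|F_i\|_{L^2(\R^n)}^2\lesssim\int Q_j(x)\,(1+|x|/R)^{-n-1}dx .
\]
Take expectations, and use stationarity, Jensen's inequality and \eqref{eq:energy}. This yields
\[
\sum_j\E\prod_{i=1}^n|\chi_{\varsigma_i}(D)w_j|^{\frac2{n-1}}\lesssim_{K,\eta}\delta^{\frac1{n-1}-\eta}.
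\]
Choose $\eta=1/n$. By Chebyshev's inequality, the contribution of the broad case tends to $0$ with $\e$, for fixed $K$ and $\gamma$. Letting $K\to\infty$ afterwards completes the proof. \qed

\section{Proof of Proposition \ref{prop:cover}}\label{sec:cover}

Let $(\Omega,\mu)$ be a compact model of the system generated by $v$. For $\omega,\omega'\in\Omega$ put
\[
d_L(\omega,\omega')^2=\fint_{B_L}|v(\tau_x\omega)-v(\tau_x\omega')|^2\,dx .
\]

\subsection{Limits of pairs of samples}
Consider the countably many functions $a$ on $\Omega$ given by $f(D)v$, for monomials $f$, and by the $L^4(\ZS)$-valued functions $(v_\theta)_\theta$ and $(\tilde v_\theta)_\theta$, for dyadic $\delta$. Approximate each $a$ in $L^4(\mu)$ by a sequence of continuous functions $a_l$. Let $\mathcal F$ consist of the functions $\|a-a_l\|^4$ and a countable dense subset of $C(\Omega)$.

By the pointwise ergodic theorem and Egorov's theorem, there is a set $G$ with $\mu(G)\ge1-\eta$ such that
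\[
\fint_{LB}F(\tau_x\omega)\,dx\longrightarrow\int F\,d\mu\qquad(L\to\infty)
\]
uniformly in $\omega\in G$, for each $F\in\mathcal F$ and each ball $B$ with rational center and radius. We may assume that the sample path of each $\omega\in G$ is a tempered solution of the Helmholtz equation.

Given $\omega_1,\dots,\omega_l\in G$, their \emph{empirical measure at scale $L$} is the law of
\[
(z,\tau_{Lz}\omega_1,\dots,\tau_{Lz}\omega_l),\qquad z\text{ uniform in }B_4 .
\]
Consider a weak limit of such measures as $L\to\infty$, where the points may depend on $L$. It is invariant under the diagonal action that fixes $z$. Conditionally on $z$, each coordinate has law $\mu$. Write $v^i$ for $v$ evaluated at the $i$th coordinate. By the choice of $\mathcal F$, integrals of expressions of degree at most four in the functions $a$ converge along with the measures.

\begin{lemma}\label{lem:pair}
In any such limit, $\E[v^1v^2|\cI]=K(z)$ for a function $K\in H^{1/2}_{\rm loc}(B_4)$.
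\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_4)$, and fix a dyadic $\delta$. Form $q_\theta$, $r_\theta$ and $Q_\delta$ from the two sample paths, and regard them as functions of $z=x/L$. By \eqref{eq:transport},
\[
\theta\cdot\nabla_z(\chi q_\theta)=\delta\dv_z(\chi r_\theta)+s_\theta,\qquad s_\theta=(q_\theta\theta-\delta r_\theta)\cdot\nabla\chi .
\]
For large $L$, the three functions $\chi q$, $\chi r$, $s$ are bounded in $L^2(dz\,d\theta)$ by a constant independent of $\delta$, because of $(\mathrm H_4)$. By Lemma \ref{lem:avg}, the part of $\chi Q_\delta$ with frequencies $|k|\ge1/\delta$ has $L^2$ norm $O(\delta^{1/2})$. The remaining part is bounded and equicontinuous as $L\to\infty$.

Hence, in the limit, $\chi(z)Q_\delta(v^1,v^2)$ is within $O(\delta^{1/2})$ of a function of $z$ in $L^2$. By \eqref{eq:Qmean}, the same holds for $\chi(z)\E[v^1v^2|\cI]$. Letting $\delta\to0$ shows that $\E[v^1v^2|\cI]$ is a function $K(z)$.

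Conditionally on $z$, the cross-spectral measure of $v^1$ and $v^2$ has a density $p(z,\theta)$. It is bounded, by $(\mathrm H_2)$ and Cauchy--Schwarz, and $K=\int p\,d\theta$. Apply \eqref{eq:wron} to the sample paths of $f(D)v^1$ and $v^2$, test against $\chi(x/L)$, and pass to the limit. This gives
\[
\iint f(\theta)\,p(z,\theta)\,\theta\cdot\nabla\chi(z)\,d\theta\,dz=0
\]
for all monomials $f$ and all $\chi$. Thus $\theta\cdot\nabla_zp=0$. Now apply Lemma \ref{lem:avg} to $\chi p$, with $r=0$ and with $\delta=1/|k|$ at each frequency $|k|\ge1$. It gives $\int|k||\widehat{\chi K}(k)|^2dk<\infty$.
\end{proof}

\subsection{Many patterns produce a step}

\begin{lemma}\label{lem:doubling}
There is $N$ such that the following holds for all $L\ge N$. Among any $N$ points of $G$ whose mutual $d_L$-distances are at most $\e$, two have $d_{2L}$-distance less than $\e/10$.
\end{lemma}

\begin{proof}
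Otherwise there are arbitrarily large families, at arbitrarily large scales $L$, in which every pair satisfies
\begin{equation}\label{eq:sep}
d_L\le\e,\qquad d_{2L}\ge\e/10 .
\end{equation}
The empirical measures of $l$-tuples lie in a compact metric space. By Ramsey's theorem, for each $m$ we can find an ordered subfamily of size $m$, at a scale $L\ge m$, with the following property: for each $l\le m$, the empirical measures of all increasing $l$-tuples are within $1/m$ of each other.

A diagonal argument gives a limit law for $(z,\omega_1,\omega_2,\dots)$. It is translation invariant, and it does not change when $(\omega_i)$ is replaced by a subsequence. By the theorem of de Finetti and Ryll-Nardzewski \cite[Theorem 1.1]{Kal}, the pairs $(z,\omega_i)$ are independent and identically distributed conditionally on their tail $\sigma$-algebra $\cT$. This $\sigma$-algebra is a factor, and $z$ is $\cT$-measurable. Put
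\[
v^\flat=\E[v^i|\cT],\qquad w^i=v^i-v^\flat .
\]

Lemma \ref{lem:pair} gives $\E[v^1v^2|\cI]=K(z)$. Condition this identity on $\cT$, on $(\cT,\omega_1)$ and on $(\cT,\omega_2)$. These operations commute with $\E[\,\cdot\,|\cI]$, so
\[
\E[(v^\flat)^2|\cI]=\E[v^1v^\flat|\cI]=\E[v^2v^\flat|\cI]=K(z).
\]
Also $\E[(v^i)^2|\cI]=\|v\|_2^2$, by ergodicity. Consequently
\begin{equation}\label{eq:orth}
\E[w^1w^2|\cI]=0,\qquad \E[(w^1)^2|\cI]=s(z):=\|v\|_2^2-K(z).
\end{equation}
Moreover $2s(z)=\E[(v^1-v^2)^2|\cI]$, so \eqref{eq:sep} gives
\begin{equation}\label{eq:means}
\fint_{B_1}s\le\e^2/2,\qquad\fint_{B_2}s\ge\e^2/200 .
\end{equation}

We claim that $s(z)\in[\e^2/400,\e^2]$ on a set of positive measure. If not, then the indicator of $\{s>\e^2\}$ agrees almost everywhere with a Lipschitz function of $s$, and so lies in $H^{1/2}(B_2)$. An integer-valued $H^{1/2}$ function on a ball is constant \cite[Theorem B.1]{BBM}. Hence either $s>\e^2$ or $s<\e^2/400$ almost everywhere on $B_2$. Both contradict \eqref{eq:means}.

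Condition on a typical ergodic component of $\cT$ on which $s(z)\in[\e^2/400,\e^2]$. Conditional independence and \eqref{eq:orth} persist. The field $v^1$ still has the law of $v$, since that law is ergodic, and $v^\flat$ is now ergodic. The spectral measure of $w^1$ is dominated by that of $v$. Let $\Gamma$ be the conditional covariance of $w^1$ over $\cT$. By conditional independence, the mean ergodic theorem and \eqref{eq:orth},
\[
\fint_{B_R}\fint_{B_R}\E\,\Gamma(x,y)^2\,dx\,dy=\Big\|\fint_{B_R}w^1(x)w^2(x)\,dx\Big\|_2^2\longrightarrow0 .
\]
So $\Gamma$ is weakly mixing, and Theorem \ref{thm:cov} shows that $\E[(w^1)^2|\cT]$ is constant. Thus $(v^1,v^\flat)$ is a step of size $s(z)$. This contradicts the rigidity of $v$.
\end{proof}

By Lemma \ref{lem:doubling}, for $L\ge N$ a subset of $G$ of $d_L$-diameter at most $\e$ is covered by $N$ sets of $d_{2L}$-diameter at most $\e/5$. Fix a large dyadic $L_0\ge N$. The sample paths of points of $G$ are bounded in $L^2(B_{2L_0})$, and hence precompact in $L^2(B_{L_0})$ by elliptic regularity. By induction, $G$ is covered by $O(N^k)$ sets of $d_L$-diameter at most $\e$ when $L=2^kL_0$. Choose one point of $G$ in each, and let the $g_i$ be their sample paths. For large $L$ they satisfy $\fint_{B_L}g_i^2\le2$. This proves Proposition \ref{prop:cover}. \qed

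\section{Proof of Theorem \ref{thm:main}}\label{sec:eig}

Clearly (ii) implies (iii). Assume (i). The functional $\sup_g\fint_{B_R}|u*g|^p$ is continuous in $u$, and its values at $e_{\lambda,x}$ are uniformly integrable because $\|e_\lambda\|_{L^{2p}}$ is bounded. So its mean converges to its mean for $\Psi$. The field $\Psi$ is ergodic, since its spectral measure has no atoms. Apply the mean ergodic theorem in the space of weakly continuous functions on $\cG_L$. Together with \eqref{eq:AH}, this gives
\[
\cN_p(L)=\sup_{g\in\cG_L}\|\Psi*g(0)\|_p\lesssim\sqrt p ,
\]
which is (ii). From now on we assume (iii).

\subsection{Local limits}
Let $O$ be a coordinate ball with a smooth orthonormal frame, and let $x$ be uniform in $O$. Pass to a subsequence along which the eigenfunctions have a semiclassical measure and $(x,e_{\lambda,x})$ converges in law to a pair $(x,u)$. The limit is invariant under translations of $u$ that fix $x$, and $u$ is a wave; see \cite{ABL,Ing}.

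For $a\in C_c^\infty(\R^n)$, let $\mathrm{Op}(a)$ be the semiclassical quantization of $a$, regarded as a symbol on $T^*O$ by means of the frame. These operators are uniformly bounded on every $L^p$, locally in $O$. Moreover, $\mathrm{Op}(a)e_\lambda(x)$ converges in law to $a(D)u(0)$, jointly with $(x,e_{\lambda,x})$ and with all moments. Hence the semiclassical measure over $O$ is $dx\,\sigma_x(d\xi)$, where $\sigma_x$ is the spectral measure of $u$ given $x$.

\subsection{The ergodic components are Gaussian}
Put
\[
Z_p(L)=\sup_{g\in\cG_L}\E\big[|u*g(0)|^p\,\big|\,\cI\big]^{1/p}.
\]
For each $R$, stationarity gives $Z_p(L)^p\le\E[\sup_g\fint_{B_R}|u*g|^p\,|\,\cI]$. Hence $\|Z_p(L)\|_p\lesssim_O\cN_p(L)$.

Let $f\in C^\infty(\ZS)$, and fix a nonzero radial function $0\le\chi\in C_c^\infty(B_1)$. Put
\[
g_L(y)=c\,L^{-1}\chi(y/L)\int_\ZS e^{iy\cdot\theta}f(\theta)\,d\theta .
\]
For a suitable $c=c(\chi)$, we have $\widehat{g_L}\to f$ uniformly on $\ZS$. The dual form of \eqref{eq:AH} gives $\|g_L\|_2\lesssim L^{-1/2}\|f\|_{L^2(\ZS)}$. By Fatou's lemma, almost every ergodic component of $u$ satisfies $(\mathrm H_{2n})$ with constant $O(\liminf_LZ_{2n}(L))$. By the first condition in (iii), this constant is in $L^{2n}$. In particular it is almost surely finite, and $u$ itself satisfies $(\mathrm H_{2n})$.

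By the second condition in (iii) and the Borel--Cantelli lemma, almost surely $Z_p(L)\le L^{(n-1-\kappa)/2}$ for every integer $p\ge2$ and all large dyadic $L$. Alternative (b) of Theorem \ref{thm:dich} would give $Z_p(L)\ge cL^{(n-1)/2-\alpha/p}$, which is impossible for $p>2\alpha/\kappa$. So almost every ergodic component is Gaussian.

\subsection{The spectral measure depends only on the base point}
Let $\sigma_\cI$ be the spectral measure of the ergodic component. We show that it is a function of $x$, by repeating the first part of the proof of Lemma \ref{lem:pair} on $M$.

Fix a small $\delta$. Put $e_\theta=\mathrm{Op}(b_\theta)e_\lambda$ and $q_\theta=|e_\theta|^2$, and consider the current $J_\theta=\lambda^{-1}\operatorname{Im}(\overline{e_\theta}\nabla e_\theta)$. We have
\[
(\Delta+\lambda^2)e_\theta=[\Delta,\mathrm{Op}(b_\theta)]e_\lambda=O_\delta(\lambda)\quad\text{in }L^4_{\rm loc}.
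\]
Hence $\dv J_\theta=O_\delta(1)$ in $L^2_{\rm loc}$. Define $r_\theta$ by writing $J_\theta=q_\theta\theta-\delta r_\theta$ in the frame. Since moments converge and $u$ satisfies $(\mathrm H_4)$, the local $L^2$ norms of $q_\theta$ and $r_\theta$ are bounded for large $\lambda$, independently of $\delta$.

Given $\chi\in C_c^\infty(O)$, write $\chi=\sum\chi_i$, with boundedly overlapping supports of diameter $O(\delta)$. On each support choose linear coordinates in which the frame is standard up to $O(\delta)$. After absorbing this error and the variation of the volume density, we have
\[
\theta\cdot\nabla(\chi_iq_\theta)=\delta\dv r_{i,\theta}+s_{i,\theta},\qquad
\sum_i\|r_{i,\theta}\|_2^2\lesssim1,\qquad\sum_i\|s_{i,\theta}\|_2^2\lesssim_\delta1 .
\]
Let $\phi\in C(\ZS)$ with $|\phi|\le1$. Apply Lemma \ref{lem:avg} at frequencies above a threshold depending on $\delta$. It shows that, as $\lambda\to\infty$, the function $\chi\int\phi\,q_\theta\,d\theta$ stays within $O(\delta^{1/2})$ of a compact subset of $L^2(O)$. In the limit, $\chi(x)\int\phi\,|u_\theta|^2d\theta$ is therefore within $O(\delta^{1/2})$ of a function of $x$. Its conditional expectation on $\cI$ is
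\[
\chi(x)\int\Big(\int_\ZS\phi(\theta)b_\theta(\xi)^2\,d\theta\Big)\,d\sigma_\cI(\xi),
\]
which tends to $\chi(x)\int\phi\,d\sigma_\cI$ as $\delta\to0$. Thus $\sigma_\cI$ is a function of $x$, and so equals $\sigma_x$.

A centered Gaussian field is determined by its spectral measure. This proves the last assertion of Theorem \ref{thm:main}.

Almost every $\sigma_x$ is absolutely continuous, by $(\mathrm H_2)$ for the components. Covering $M$ by finitely many balls $O$, we see that every semiclassical measure of the sequence is absolutely continuous. If the geodesic flow is ergodic, it must be the Liouville measure. Then $\sigma_x$ is uniform, and $u$ has the law of $\Psi$ independently of $x$. This holds along every convergent subsequence, and $\Psi$ is isotropic, so (i) follows. \qed

\section{Sharpness examples}\label{sec:ex}

\begin{example}[The sphere cannot be replaced by the paraboloid]
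Let $G_1,G_2$ be independent circular complex Gaussian fields on $\R^2$. Let each be stationary, with spectral measure $d\xi$ on $\{(\xi,\xi^2):1\le\xi\le2\}$. Put
\[
u(x_1,x_2,t)=\operatorname{Re}\big(G_1(x_1,t)\,G_2(x_2,t)\big).
\]
The spectral measure of $u$ has bounded density on a patch of the elliptic paraboloid in $\R^3$ and its reflection through the origin. The field is ergodic, since translation in $x_i$ acts ergodically on $G_i$ and fixes the other factor. Each $f(D)u$ lies in the second Wiener chaos, so the analogue of $(\mathrm H_p)$ holds for all $p$ by Gaussian hypercontractivity. But $\E u^4=6(\E u^2)^2$.

Thus Theorem \ref{thm:dich} and Corollary \ref{cor:hyp}, unlike the extension estimates of \cite{GWX}, do not hold for all positively curved hypersurfaces. The proof breaks down in Case 2 of Section \ref{sec:cov}, where we used that the direction of propagation is the frequency itself.
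\end{example}

\begin{example}[Absolute continuity is needed]
Let $\Psi_1,\Psi_2$ be independent planar random waves, and put $u(x',x'')=\Psi_1(x'/\sqrt2)\Psi_2(x''/\sqrt2)$ on $\R^4$. This is a non-Gaussian ergodic wave. Its spectral measure $\sigma$ is atomless and carried by a torus in $\ZS$, and $\|f(D)u\|_p\lesssim_p\|f\|_{L^2(\sigma)}$ for all $p$. So surface measure cannot be replaced by an arbitrary atomless measure in Corollary \ref{cor:hyp}. The conditional covariance of $u$ over $\Psi_1$ is weakly mixing and not constant, so the same is true of Theorem \ref{thm:cov}.
\end{example}

\begin{example}[Ordinary $L^p$ norms are not enough]
On a flat torus, the eigenfunctions $\sqrt2\cos(k\cdot x)$ are uniformly bounded, and their local limits are plane waves with a random phase. So the last assertion of Theorem \ref{thm:main} fails if (iii) is omitted.
\end{example}

\end{document}
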